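# Ran spaces do not determine closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension at least 8 there are infinitely many pairwise non-homeomorphic, closed, simply connected smooth manifolds whose Ran spaces are stratified homotopy equivalent. Their configuration categories are equivalent too, integrally and for all numbers of points at once. More generally, after multiplication by a large sphere, the closed smooth manifolds in any simple homotopy type have only finitely many configuration categories. The proofs rest on an analogue, for the little discs operad, of the finiteness of the image of the $J$-homomorphism.

## 1. Introduction

The Ran space $\mathrm{Ran}(M)$ of a manifold $M$ is the space of its nonempty finite subsets, stratified by cardinality. Douteau and Labeye [DL, Question 2] ask how much of the homeomorphism type of $M$ can be recovered from the stratified homotopy type of $\mathrm{Ran}(M)$. Ayala, Francis and Tanaka ask a closely related question [AFT1, Question 1.5.6].

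The configuration category $\mathrm{con}(M)\to\mathrm{Fin}$ records all configuration spaces of $M$, together with the ways points can collide or be forgotten. Write $M\approx N$ if $\mathrm{con}(M)$ and $\mathrm{con}(N)$ are equivalent over the category $\mathrm{Fin}$ of finite sets. This has two consequences.

- The ordered configuration spaces $\mathrm{Conf}_r(M)$ and $\mathrm{Conf}_r(N)$ are $\Sigma_r$-equivariantly homotopy equivalent for every $r$.
- The Ran spaces are stratified homotopy equivalent for the final (colimit) topology. They are weakly so for the Hausdorff and weighted topologies of [DL]. See Proposition 5.2.

### Previous results

Longoni and Salvatore [LS] showed that configuration spaces distinguish certain homotopy equivalent lens spaces. So the stratified Ran space sees more than the homotopy type of a closed manifold.

For closed simply connected manifolds, homotopy invariance of configuration spaces is a long-standing conjecture. It is known stably [AK], over the reals [CW, Id], and for two points in a 2-connected manifold [Le]. The recent preprint [HI] proves it for at most $c$ points in a $c$-connected closed smooth manifold, and for a Postnikov truncation when the number of points is arbitrary. To my knowledge, no two non-homeomorphic closed manifolds were known to have equivalent configuration categories or equivalent stratified Ran spaces.

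For the little discs operad $E_d$, the action of $SO(d-2)$ becomes trivial after rationalising the operad [KK2, Theorem G]; see also [KW]. This does not decide whether $\pi_*BO(d)\to\pi_*B\mathrm{Aut}(E_d)$ has finite image. A class could have finite order on each truncation of $E_d$, with the orders tending to infinity.

### New results

Fix $n\ge4$. Let $M_k$ be the total space of the linear $S^n$-bundle over $S^4$ classified by $k\in\pi_4BSO(n+1)=\mathbb Z$.

**Theorem A.** *The following are equivalent:*

1. $M_k\approx M_l$;
2. *$\mathrm{Ran}(M_k)$ and $\mathrm{Ran}(M_l)$ are stratified homotopy equivalent;*
3. *$M_k$ and $M_l$ are homotopy equivalent;*
4. $k\equiv\pm l\pmod{24}$.

*On the other hand, $M_k$ and $M_l$ are homeomorphic only if $k=\pm l$. Thus the manifolds $M_{24t}$, $t\geq 0$, are pairwise non-homeomorphic, and their Ran spaces are all stratified homotopy equivalent to $\mathrm{Ran}(S^4\times S^n)$.*

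In particular, the homotopy invariance conjecture holds within this family for every number of points. The next theorem applies to all closed smooth manifolds, with any fundamental group.

**Theorem B.** *For every $m$ there are positive integers $\kappa$ and $d_0$ with the following properties. Let $M$ be a closed connected smooth $m$-manifold and let $d\ge d_0$.*

1. *If $f:N\to M$ is a simple homotopy equivalence of closed smooth manifolds and $TN-f^*TM\in\kappa\cdot KO(N)$, then $N\times S^d\approx M\times S^d$.*
2. *As $N$ ranges over all closed smooth manifolds simple homotopy equivalent to $M$, the manifolds $N\times S^d$ fall into finitely many $\approx$-classes.*
3. *If $H^{4j}(M;\mathbb Q)\ne0$ for some $j>0$, then infinitely many pairwise non-homeomorphic closed smooth manifolds are $\approx M\times S^d$.*

Both theorems come from a result about the map $J_E:BO(d)\to B\mathrm{Aut}(E_d)$, where $\mathrm{Aut}$ denotes derived automorphisms. For vector bundles $\xi,\eta$ of rank $d$ over $X$, write $\xi\sim\eta$ if the resulting maps $X\to B\mathrm{Aut}(E_d)$ are homotopic. Let $m_j$ be the denominator of $B_{2j}/4j$, so that $m_1=24$ and $m_2=240$. This is the order of the classical image of $J$ on $\pi_{4j}BO$.

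**Theorem C.**

1. *Let $\rho\in\pi_4BSO(4)$ be the image of a generator of $\pi_4BSO(3)$. Then $J_E(12\rho)=0$ in $\pi_4B\mathrm{Aut}(E_4)$.*
2. *For $d\ge2^{2j+1}+4j$, the image of $\pi_{4j}BO(d)\to\pi_{4j}B\mathrm{Aut}(E_d)$ has order $m_j$ if $j$ is odd, and order $m_j$ or $2m_j$ if $j$ is even.*
3. *For every $m$ there are positive integers $\kappa,d_0$ such that the following holds. If $\xi,\eta$ are bundles of rank $d\ge d_0$ over a finite connected complex $X$ of dimension at most $m$, and $\xi-\eta\in\kappa\cdot KO(X)$, then $\xi\sim\eta$.*

The link with manifolds is the following. Let $S^\xi$ denote the total space of the fibrewise one-point compactification of $\xi$.

**Theorem D.** *If $\xi\sim\eta$ over a closed smooth manifold, then $S^\xi\approx S^\eta$.*

By Theorems C(2) and D, none of the rational Pontryagin classes $p_j$ is an invariant of the configuration category or of the stratified Ran space.

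### Method and scope

We use Galois symmetry as Quillen and Sullivan did for the Adams conjecture (see [Su]), together with Adams's reduction to line bundles over products of 2-spheres [Ad]. The idea of spreading the Galois symmetry of $E_2$ to $E_d$ by additivity is due to Boavida de Brito and Horel [BH], and it is used rationally in [KK2]. Here it gives bounds on orders that do not depend on the arity. A local-to-global principle then makes these bounds integral.

I do not prove the general homotopy invariance conjecture, and I do not decide the factor 2 in Theorem C(2).

## 2. Conventions and quoted results

We work with $\infty$-categories. An *operad* is a presheaf of spaces on the category $\Omega$ of trees that satisfies the Segal condition and has a contractible space of colours. It is *reduced* if its spaces of operations of arity 0 and 1 are contractible.

For a Euclidean space $V$, let $E_V$ be the little discs operad with its $O(V)$-action. A Euclidean bundle $\xi$ over $X$ gives a local system of operads $E_\xi:x\mapsto E_{\xi_x}$. The relation $\xi\sim\eta$ says that $E_\xi\simeq E_\eta$.

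**(Q1) Completion** [BH, §§2–3]. Fix a prime $p$. Completion $X\mapsto\widehat X$, from spaces to $p$-profinite spaces, has a right adjoint $\mathrm{Mat}$. Completion preserves colimits and finite products of finite complexes. If $X$ is simply connected of finite type, then $\pi_*\mathrm{Mat}\widehat X=\pi_*X\otimes\mathbb Z_p$. The space $\mathrm{Mat}\,\widehat{E_2(r)}$ is aspherical, and its fundamental group is the pro-$p$ completion of the pure braid group.

We complete presheaves objectwise, and write $\xi\sim_p\eta$ if $\widehat E_\xi\simeq\widehat E_\eta$. By adjunction,
$$\mathrm{Map}(\widehat E_d,\widehat E_d)=\mathrm{Map}(E_d,\mathrm{Mat}\,\widehat E_d),$$
and $\mathrm{Mat}\,\widehat E_d$ is a reduced operad.

**(Q2) Galois symmetry** (Drinfeld; see [BH, Theorem E]). For each $a\in\mathbb Z_p^\times$, some automorphism of $\widehat E_2$ acts by $a$ on $\pi_1\widehat E_2(2)=\mathbb Z_p$. This is the surjectivity of the cyclotomic character of the pro-$p$ Grothendieck–Teichmüller group.

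**(Q3) Additivity.** There is a functor $\iota$ from the category of simplices of the nerve of $\mathrm{Fin}$ to $\Omega$, such that $\iota^*E_V$ models the configuration category of $V$, naturally for isometries [BW1, §§3, 7]. For every reduced operad $O$, the map
$$\mathrm{Map}(E_d,O)\to\mathrm{Map}(\iota^*E_d,\iota^*O)$$
is an equivalence [BW1, Theorem 7.5]. There is an $O(V)\times O(W)$-equivariant equivalence
$$\iota^*E_V\boxtimes\iota^*E_W\simeq\iota^*E_{V\oplus W}$$
[BW2, Theorems 2 and 2.8]. Here $\boxtimes$ denotes the bifunctor $\Lambda(-\boxtimes^{\mathrm{pre}}-)$ of [BW2, Definitions 1.3 and 2.3]. Each value of $Y\boxtimes Y'$ is a colimit of products of a value of $Y$ with a value of $Y'$, over an indexing diagram independent of $Y$ and $Y'$.

**(Q4) The arity tower** ([GW]; see also [KK1, §7]). For reduced $O$ we have
$$\mathrm{Map}(E_d,O)=\lim_k\mathrm{Map}_{\le k}(E_d,O).$$
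Each stage is built from the spaces $O(i)$ by finitely many homotopy pullbacks, naturally in $O$. The finiteness holds because the Fulton–MacPherson spaces and their boundaries are finite free $\Sigma_k$-complexes.

Let $d\ge3$, and let $E_d^{\mathbb Q}$ be the rationalisation of $E_d$. The long exact sequences of these pullbacks show, for $i\ge2$, that $\pi_i\mathrm{Map}_{\le k}(E_d,E_d)$ is finitely generated and has rationalisation $\pi_i\mathrm{Map}_{\le k}(E_d,E_d^{\mathbb Q})$. The base points are the canonical maps.

**(Q5) Graph homology** [FTW]. For $d\ge3$ and $i\ge2$, the group $\pi_i\mathrm{Map}(E_d,E_d^{\mathbb Q})$ is the degree $i$ homology of Kontsevich's graph complex $\mathrm{GC}^2_d$. This homology has two parts:

- the classes of $r$-gons, in degree $d-r$, for $r\equiv2d+1\pmod4$;
- the homology of the complex of connected graphs whose vertices are all at least trivalent.

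A graph with $v$ vertices and loop order $g$ has degree $g(d-1)-v+1$. In the second part $g\ge2$ and $v\le2g-2$, so the degree is at least $2d-3$. Hence, for even $d\ge 4$,
$$\pi_i\mathrm{Map}(E_d,E_d^{\mathbb Q})=0\qquad\text{if $i$ is even and }2\le i<2d-3.\tag{1}$$

## 3. Galois symmetry and a local-to-global principle

**Lemma 3.1.** *The relations $\sim$ and $\sim_p$ are preserved by pullbacks and Whitney sums.*

*Proof.* The claim about pullbacks is clear. By (Q3), applied to $O=E_d$ and to $O=\mathrm{Mat}\,\widehat E_d$, the functor $\iota^*$ induces equivalences
$$B\mathrm{Aut}(E_d)\simeq B\mathrm{Aut}(\iota^*E_d),\qquad B\mathrm{Aut}(\widehat E_d)\simeq B\mathrm{Aut}(\iota^*\widehat E_d).$$
So both relations can be tested after applying $\iota^*$.

The equivariance in (Q3) gives $\iota^*E_{\xi\oplus\eta}\simeq\iota^*E_\xi\boxtimes\iota^*E_\eta$. This proves the claim for $\sim$. The formula for $\boxtimes$ also makes sense in $p$-profinite spaces, and by (Q1) we get $\iota^*\widehat E_{\xi\oplus\eta}\simeq\iota^*\widehat E_\xi\boxtimes\iota^*\widehat E_\eta$. This proves the claim for $\sim_p$. ∎

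The next two proofs use the standard formula for maps of presheaves,
$$\mathrm{Map}(E_d,O)=\lim_{(T,x)}O(T),\tag{2}$$
where the limit is over the $\infty$-category of pairs $T\in\Omega$, $x\in E_d(T)$.

**Lemma 3.2.** *If $L$ is a complex line bundle and $a$ is an integer prime to $p$, then $L\sim_pL^{\otimes a}$.*

*Proof.* Put $O=\mathrm{Mat}\,\widehat E_2$. Each $O(T)$ is a 1-type, so $\mathrm{Aut}(\widehat E_2)$ is a 1-type by (2). An element of its fundamental group is a compatible family of elements $z_{T,x}\in\pi_1(O(T),x)$. Since $E_2(T)$ is connected, the vanishing of $z_{T,x}$ does not depend on $x$.

Suppose the family vanishes in arity 2. By the Segal condition it vanishes on binary trees. By composition it vanishes in every arity, and by the Segal condition again it vanishes on all trees. So evaluation in arity 2 gives an injection
$$\pi_1\mathrm{Aut}(\widehat E_2)\hookrightarrow\pi_1\mathrm{Aut}(\widehat{S^1})=\mathbb Z_p.$$
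Conjugation by an automorphism of degree $a$ acts on the target by multiplication by $a$. By (Q2), some element of $\pi_1B\mathrm{Aut}(\widehat E_2)$ therefore acts on $\pi_2B\mathrm{Aut}(\widehat E_2)$ by multiplication by $a$.

Based maps from $\mathbb{CP}^\infty$ to the 2-type $B\mathrm{Aut}(\widehat E_2)$ are classified by their effect on $\pi_2$. The maps given by the universal line bundle and by its $a$-th power thus differ by the action of $\pi_1$. Hence they are freely homotopic. ∎

**Proposition 3.3.** *Let $d$ and $i$ be even, with $4\le i<2d-3$. If $y\in\pi_iB\mathrm{Aut}(E_d)$ vanishes in $\pi_iB\mathrm{Aut}(\widehat E_d)$ for every prime $p$, then $y=0$.*

*Proof.* Regard $y$ as an element of $\pi_{i-1}\mathrm{Map}(E_d,E_d)$.

*Step 1: $y$ is divisible by every prime power.* Fix $p$ and put $C=S^2\cup_pe^3$. Call a space $Z$ *$C$-null* if $Z\to\mathrm{Map}(C,Z)$ is an equivalence. Such spaces are closed under limits.

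The space $E_d(T)$ is simply connected of finite type. So the fibre of $E_d(T)\to\mathrm{Mat}\,\widehat E_d(T)$ has uniquely $p$-divisible homotopy groups, and is $C$-null. By (2), the fibre $F$ of
$$\mathrm{Map}(E_d,E_d)\to\mathrm{Map}(E_d,\mathrm{Mat}\,\widehat E_d)$$
is $C$-null. Hence $p$ acts invertibly on $\pi_sF$ for $s\ge3$. By hypothesis $y$ comes from $\pi_{i-1}F$, so it is divisible by every power of $p$.

*Step 2: there is no $\lim^1$ term.* Put $A_k=\mathrm{Map}_{\le k}(E_d,E_d)$. The groups $\pi_{i-1}A_k$ are finitely generated by (Q4), so $y$ vanishes in each of them by Step 1. By the Milnor sequence, $y$ lies in $\lim^1_k\pi_iA_k$.

By (1), (Q4) and the Milnor sequence for the rational tower, $\lim_k(\pi_iA_k\otimes\mathbb Q)=0$. A tower of finite-dimensional vector spaces with zero limit is pro-zero. So for each $k$ there is an $l\geq k$ such that $\pi_iA_l\to\pi_iA_k$ has finite image. The tower $(\pi_iA_k)_k$ therefore satisfies the Mittag-Leffler condition, and its $\lim^1$ vanishes. ∎

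## 4. Proof of Theorem C

**Lemma 4.1.** *Let $\Pi$ be a product of spheres of positive dimensions, of total dimension $i$, and let $q:\Pi\to S^i$ be the collapse onto the top cell. If $y\in\pi_iY$ and $y\circ q$ is nullhomotopic, then $y=0$.*

*Proof.* A based map that is freely nullhomotopic is also nullhomotopic as a based map. By the Puppe sequence, $y$ factors through the suspension of the attaching map of the top cell of $\Pi$. This suspension is null, because the top cell splits off $\Sigma\Pi$. ∎

### Part (1)

Let $\Pi=S^2\times S^2$, with standard generators $x,y\in H^2(\Pi)$. Let $L_\pm$ be the line bundles with first Chern classes $x\pm y$. For odd $a$, consider the oriented bundle of real rank 4
$$V_a=L_+^{\otimes a}\oplus L_-.$$
Its characteristic classes are
$$w_2=0,\qquad e=a(x+y)(x-y)=0,\qquad p_1=a^2(x+y)^2+(x-y)^2=2(a^2-1)xy.$$

Since $w_2=0$, the bundle is trivial on $S^2\vee S^2$, so it is pulled back along $q$. Elements of $\pi_4BSO(4)$ are determined by $e$ and $p_1$. We have $e(\rho)=0$, and we may choose the sign of $\rho$ so that $p_1(\rho)=4$. Thus
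$$V_a\cong q^*\Big(\tfrac{a^2-1}{2}\,\rho\Big).$$
In particular $V_1$ is trivial.

If $p\nmid a$, Lemmas 3.1 and 3.2 give $V_a\sim_pV_1$. By Lemma 4.1, the class $\frac{a^2-1}{2}\rho$ then vanishes in $\pi_4B\mathrm{Aut}(\widehat E_4)$. Taking $a=3$ shows that $4\rho$ vanishes for $p\ne3$. Taking $a=5$ shows that $12\rho$ vanishes for $p=3$. Proposition 3.3, with $d=i=4$, gives $J_E(12\rho)=0$.

### Part (2)

First let $d=2^{2j+1}+4j$. Put $\Pi=(S^2)^{2j}$, and let $L_1,\dots,L_{2j}$ be the Hopf bundles of the factors. A generator $\beta\in\widetilde K(S^{4j})$ satisfies
$$q^*\beta=\prod_s(L_s-1)=W_0-W_1,$$
where $W_0$ and $W_1$ are each sums of $2^{2j-1}$ line bundles. Let $\psi^aW_0$ and $\psi^aW_1$ be the sums of the $a$-th powers of these line bundles.

Since $\dim\Pi=4j$, there is a complex bundle $C_a$ of rank $2j$ such that $W_0\oplus\psi^aW_1\oplus C_a$ is trivial. For $p\nmid a$, Lemmas 3.1 and 3.2 give
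$$\psi^aW_0\oplus W_1\oplus C_a\ \sim_p\ W_0\oplus\psi^aW_1\oplus C_a.$$
The left side has real rank $d$ and reduced class $q^*(\psi^a\beta-\beta)=(a^{2j}-1)q^*\beta$.

Let $\beta_{\mathbb R}\in\pi_{4j}BO(d)=\mathbb Z$ be the realification of $\beta$. As $d>4j$, the left side is isomorphic to the pullback of $(a^{2j}-1)\beta_{\mathbb R}$. By Lemma 4.1, the image of $\beta_{\mathbb R}$ in $\pi_{4j}B\mathrm{Aut}(\widehat E_d)$ is killed by
$$g_p=\gcd\{a^{2j}-1:\ p\nmid a\}.$$
Taking $a$ to be a prime other than $p$ shows that $g_p$ is a power of $p$. By [Ad, II, §2], $g_p$ is the $p$-part of $m_j$.

Proposition 3.3 now gives $J_E(m_j\beta_{\mathbb R})=0$. By Lemma 3.1 the same holds for all larger $d$. The class $\beta_{\mathbb R}$ is a generator if $j$ is odd and twice a generator if $j$ is even. So the order of the image divides $m_j$ or $2m_j$, respectively.

Conversely, $E_\xi(2)$ is the sphere bundle of $\xi$, so the classical $J$-homomorphism factors through $J_E$. Hence the order of the image is a multiple of $m_j$ [Ad].

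### Part (3)

For a finite connected complex $X$, let $T(X)\subset\widetilde{KO}(X)$ be the set of classes represented by a bundle that is $\sim$-equivalent to a trivial bundle. By Lemma 3.1, every representative of large rank of such a class has this property, and $T$ is preserved by sums and pullbacks.

The set $T(X)$ is also closed under negatives. Indeed, if $\xi\sim\mathbb R^d$ and $\xi\oplus\eta$ is trivial, then $\mathbb R^d\oplus\eta\sim\xi\oplus\eta$. So $T(X)$ is a subgroup. We show that it has finite index.

*James constructions.* By part (2), choose a nonzero $\zeta\in T(S^{4j})$. Let $Y_r$ be the $r$-th stage of the James construction on $S^{4j}$, so that $\bigcup_rY_r\simeq\Omega S^{4j+1}$. Since $BO$ is a loop space, $\zeta$ extends to compatible classes $\zeta_r\in\widetilde{KO}(Y_r)$. The pullback of $\zeta_r$ to $(S^{4j})^r$ is the sum of the pullbacks of $\zeta$ from the factors.

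We claim that $\zeta_r\in T(Y_r)$, and argue by induction on $r$. Represent $\zeta_r$ by a bundle of large rank $d$. The map $Y_r\to B\mathrm{Aut}(E_d)$ is null on $Y_{r-1}$. So it factors through a map $y$ defined on $Y_r/Y_{r-1}=S^{4jr}$. The composite $(S^{4j})^r\to Y_r\to S^{4jr}$ is the collapse $q$, and $y\circ q$ is null by Lemma 3.1. Lemma 4.1 gives $y=0$, which proves the claim.

*Finite index.* By Serre's theorem, every class in $H^{4j+1}(\Sigma X;\mathbb Q)$ has a nonzero multiple that is pulled back from the generator of $H^{4j+1}(S^{4j+1})$. Take adjoints and pull back $\zeta_r$. We find that, for each $w\in H^{4j}(X;\mathbb Q)$, some element of $T(X)$ has Pontryagin character equal to a nonzero multiple of $w$ plus terms of higher degree.

The Pontryagin character identifies $\widetilde{KO}(X)\otimes\mathbb Q$ with $\bigoplus_{j>0}H^{4j}(X;\mathbb Q)$. So $T(X)$ spans $\widetilde{KO}(X)\otimes\mathbb Q$. Since $\widetilde{KO}(X)$ is finitely generated, $T(X)$ has finite index.

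*Uniform constants.* Apply this to the tautological bundle $\gamma$ over the Grassmannian of $m$-planes in $\mathbb R^{2m}$. We obtain $\kappa\ge1$ and $s$ with $\gamma^{\oplus\kappa}\oplus\mathbb R^s\sim\mathbb R^e$, where $e=\kappa m+s$. Put $d_0=e+m+1$.

Let $\xi,\eta$ be as in the statement. Then $\xi-\eta$ is $\kappa$ times the reduced class of a bundle $\theta$ pulled back from $\gamma$. Since $d-e>m$, we can write $\eta=\eta_0\oplus\mathbb R^e$. Stably isomorphic bundles of the same rank $d>m$ over $X$ are isomorphic. Therefore
$$\xi\cong\eta_0\oplus\theta^{\oplus\kappa}\oplus\mathbb R^s\sim\eta_0\oplus\mathbb R^e=\eta.\qquad∎$$

## 5. Configuration categories and Ran spaces

For an $m$-manifold $M$, we use the model $\mathrm{con}(M)=\mathcal{D}\mathrm{isk}_{m/M}$ of [AF, §2]. It is formed in the $\infty$-category of topological $m$-manifolds and open embeddings. It is the full subcategory of the slice over $M$ spanned by the embeddings of finite disjoint unions of copies of $\mathbb R^m$. We need three standard properties.

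- The functor $\pi_0:\mathrm{con}(M)\to\mathrm{Fin}$ is conservative.
- Its fibre over $I$ is the space $\mathrm{Conf}_I(M)$ of injections $I\to M$, naturally for open embeddings.
- Its slice over an object $U\subset M$ is $\mathrm{con}(U)$.

The next lemma abstracts the argument of [AF, Proposition 2.19]. A subscript $A$ denotes the homotopy fibre over $A$.

**Lemma 5.1.** *Let $\mathcal C$ be a preordered set, $F:\mathcal C\to\mathcal D$ a functor to an $\infty$-category, and $\phi:\mathcal D\to\mathsf A$ a conservative functor to an ordinary category.*

*Suppose that for each $A\in\mathsf A$, the diagram of spaces $(\mathcal D_{/Fc})_A\to\mathcal D_A$, indexed by $c\in\mathcal C$, is equivalent to a diagram of open subsets $Z_A(c)\subset Z_A$ of a locally path connected space. For $c\in\mathcal C_A$, let $Z^0(c)$ be the component of $Z_A(c)$ corresponding to $\mathrm{id}_{Fc}$. Assume:*

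> (∗) *If $z\in Z_A$ lies in $Z_A(c_1),\dots,Z_A(c_r)$, where $r\ge0$, then there is $c'\in\mathcal C_A$ with $z\in Z^0(c')$ and $c'\le c_i$ for all $i$.*

*Then $F$ is the localisation of $\mathcal C$ at the morphisms inverted by $\phi F$.*

*Proof.* The space $Z^0(c')$ models the slice of the $\infty$-groupoid $\mathcal D_A$ over $Fc'$, so it is weakly contractible.

For $z\in Z_A$, the objects $c'\in\mathcal C_A$ with $z\in Z^0(c')$ form a cofiltered category, by (∗). Note that the morphisms supplied by (∗) between such objects lie over $\mathrm{id}_A$, because the corresponding components share the point $z$. The same holds if $z\in Z_A(c)$ and we also require $c'\le c$. Lurie's Seifert–van Kampen theorem [Lu, Theorem A.3.1] now shows that
$$|\mathcal C_A|\to\mathcal D_A\qquad\text{and}\qquad|(\mathcal C_{/c})_A|\to(\mathcal D_{/Fc})_A\tag{3}$$
are equivalences. Here bars denote classifying spaces.

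Let $W_n(\mathcal C)$ be the category of functors $[n]\to\mathcal C$ and natural transformations inverted by $\phi F$. We claim that
$$|W_n(\mathcal C)|\to\mathrm{Map}([n],\mathcal D)$$
is an equivalence, and likewise for every $\mathcal C_{/c}\to\mathcal D_{/Fc}$. For $n=0$ this follows from (3), by comparing fibres over the maximal subgroupoid of $\mathsf A$.

For $n>0$, evaluation at the last vertex $W_n(\mathcal C)\to W_0(\mathcal C)$ is a cocartesian fibration with fibres $W_{n-1}(\mathcal C_{/c})$. By induction and the case $n=0$,
$$|W_n(\mathcal C)|\simeq\operatorname*{colim}_{c\in W_0(\mathcal C)}\mathrm{Map}([n-1],\mathcal D_{/Fc})\simeq\operatorname*{colim}_{x\in\mathcal D^{\simeq}}\mathrm{Map}([n-1],\mathcal D_{/x})\simeq\mathrm{Map}([n],\mathcal D).$$
The same argument applies to slices, since a slice of a slice is a slice. This proves the claim.

The simplicial space $|W_\bullet(\mathcal C)|$ is the Rezk nerve, which presents the localisation [MG]. The lemma follows. ∎

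**Proposition 5.2.** *If $M\approx N$ are closed smooth manifolds, then the exit-path $\infty$-categories of $\mathrm{Ran}(M)$ and $\mathrm{Ran}(N)$ are equivalent over the poset $\mathbb N_{\ge1}$. For the final topology, there are cardinality-preserving maps $\mathrm{Ran}(M)\rightleftarrows\mathrm{Ran}(N)$ that are inverse up to cardinality-preserving homotopies.*

The exit-path category is the same for all the topologies in [DL], since each stratified simplex has bounded cardinality. The first assertion is essentially contained in [AFT2]. We include a proof.

*Proof.* Let $\mathcal C$ be the set of nonempty open sets $U\subset M$ that are finite disjoint unions of open discs, ordered by the inclusions that are surjective on $\pi_0$. Let $R(U)\subset\mathrm{Ran}(M)$ be the open set of finite subsets of $U$ that meet every component.

Take $\mathsf A=\mathbb N_{\ge1}^{\mathrm{op}}$. Let $Z_n$ be the stratum of cardinality $n$, and put $Z_n(U)=Z_n\cap R(U)$. Condition (∗) holds: take small discs around the points of $z$.

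Let $\mathrm{con}(M)^s$ be the subcategory of nonempty objects and $\pi_0$-surjective morphisms. By the three properties above, Lemma 5.1 applies to $\mathcal C\to\mathrm{con}(M)^s$. We show that it also applies to $\mathcal D=\mathrm{Exit}(\mathrm{Ran}\,M)^{\mathrm{op}}$.

Identify each component of $U$ with $\mathbb R^m$, and let $x\in R(U)$ be the set of origins. Consider the space of paths $\gamma$ with $\gamma(0)=x$ and $\gamma(0,1]\subset Z_n$. Requiring $\gamma$ to stay in $R(U)$ does not change its weak homotopy type, because a compact family of paths can be shrunk into $R(U)$ by reparametrisation. For paths in $R(U)$, the homotopy
$$\gamma_s(t)=\begin{cases}(t/s)\,\gamma(s)&t<s,\\ \gamma(t)&t\ge s\end{cases}$$
is a deformation retraction onto the radial paths. These form a copy of $Z_n(U)$.

It follows that $x$ is terminal in $\mathrm{Exit}(R(U))^{\mathrm{op}}$, and that this category is equivalent over $\mathcal D$ to $\mathcal D_{/x}$. By the Yoneda lemma there is a functor $F:\mathcal C\to\mathcal D$ with $\mathcal D_{/FU}\simeq\mathrm{Exit}(R(U))^{\mathrm{op}}$, naturally in $U$. So Lemma 5.1 applies to $F$. Both localisations invert the same morphisms, and hence
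$$\mathrm{Exit}(\mathrm{Ran}\,M)^{\mathrm{op}}\simeq\mathrm{con}(M)^s$$
compatibly with cardinality. This proves the first assertion.

For the second, triangulate $M$. Geometric realisation preserves finite products and colimits. So $\mathrm{Ran}(M)$, with the final topology, is the realisation of a simplicial set, and its truncations are realisations of simplicial subsets. It therefore has a triangulation in which the truncations are subcomplexes [FP, §4.6]. After barycentric subdivision, it is the stratified realisation of a simplicial set $Y_M$ over the nerve of $\mathbb N_{\geq 1}$.

By [DW], the unit $u_M:Y_M\to\mathrm{Exit}(\mathrm{Ran}\,M)$ is a weak equivalence in the model category of stratified simplicial sets. In this model category all objects are cofibrant, and exit-path $\infty$-categories are fibrant.

Let $\Phi,\Psi$ be inverse equivalences between the two exit-path categories. Let $f,g$ be the stratified maps adjoint to $\Phi u_M$ and $\Psi u_N$. Then $\mathrm{Exit}(g)u_N=\Psi u_N$, so $\mathrm{Exit}(g)$ is homotopic to $\Psi$. Hence $\mathrm{Exit}(gf)u_M=\mathrm{Exit}(g)\Phi u_M$ is homotopic to $u_M$. The adjoint of this homotopy is a stratified homotopy from $gf$ to the identity. The same argument applies to $fg$. ∎

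## 6. Proof of Theorem D

Let $\xi$ be a Euclidean vector bundle of positive rank over a closed smooth manifold $B$. We build an $\infty$-category over $\mathrm{Fin}$ from $B$ and the local system $E_\xi$ alone. We then identify it with $\mathrm{con}(S^\xi)$.

The idea is that a neighbourhood of $\infty$ in a sphere is the complement of a ball. A nested system of discs in the sphere can therefore be described by a tree of balls, and hence by the operad.

### Step 1. The category attached to an operad

The closed trees, those without leaves, span a full subcategory of $\Omega$. Its objects can be described as finite posets with a greatest element, in which the elements above any given element form a chain. Its morphisms are the maps that preserve both order and incomparability. For a reduced operad $O$, the Segal condition reads
$$O(T)\simeq\prod_{e\in T}O(\mathrm{in}(e)),$$
where $\mathrm{in}(e)$ is the set of maximal elements strictly below $e$.

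Let $\mathsf F$ be the category of nonempty finite subsets $A\subset\mathbb N\cup\{\infty\}$. Its morphisms are the maps that send $\infty$ to $\infty$ whenever $\infty$ is in the source. Put $A^\circ=A\setminus\{\infty\}$.

To a chain $\alpha=(A_0\xrightarrow{f_1}\cdots\xrightarrow{f_n}A_n)$ in $\mathsf F$ we attach a closed tree $T(\alpha)$. Its elements are symbols $r_0,\dots,r_n$ and the pairs $(i,a)$ with $a\in A_i^\circ$. The order is as follows:

- $r_0>r_1>\dots>r_n$;
- $(i,a)\le(j,b)$ if $i\le j$ and $a$ maps to $b$;
- $(i,a)<r_j$, unless $j>i$ and $a$ maps to $\infty\in A_j$.

An order-preserving map $\theta:[n']\to[n]$ induces a morphism $T(\theta^*\alpha)\to T(\alpha)$, by $r_i\mapsto r_{\theta i}$ and $(i,a)\mapsto(\theta i,a)$. So
$$[n]\mapsto\coprod_\alpha O(T(\alpha))$$
is a simplicial space over the nerve of $\mathsf F$.

For $f:A\to A'$, put
$$O(f)=O\big(\{*\}\sqcup\{a\in A^\circ:f(a)=\infty\}\big)\times\prod_{b\in A'^\circ}O(f^{-1}b).$$
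Listing the sets $\mathrm{in}(e)$ gives
$$O(T(\alpha))\simeq O(f_1)\times\dots\times O(f_n)\times O(A_n^\circ).\tag{4}$$
The factor $O(f)$ is contractible when $f$ is an isomorphism of $\mathsf F$.

Hence the simplicial space is a Segal space, conservative and fibrewise complete over $\mathsf F$ in the sense of [BW1]. It presents an $\infty$-category $\mathcal T(O)$ with a conservative functor to $\mathsf F$, in which the space of lifts of a chain $\alpha$ is $O(T(\alpha))$. The construction is functorial in $O$. It is a variant of the twisted arrow category of an operad.

### Step 2. Assembly over the base

Let $\mathsf B$ be the poset of smoothly embedded closed discs $K\subset B$ of codimension zero. Let $\mathsf B^\sqcup$ be the poset of finite sets $\underline K$ of pairwise disjoint such discs. Here $\underline K\le\underline K'$ means that each disc of $\underline K$ lies in a disc of $\underline K'$.

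For a functor $\mathcal K$ from $\mathsf B^{\mathrm{op}}$ to $\infty$-categories over $\mathsf F$, let $\mathcal G(\mathcal K)\to\mathsf B^\sqcup$ be the cartesian fibration classified by
$$\underline K\mapsto\prod_{K\in\underline K}\mathcal K(K).$$
Taking the disjoint union of the underlying finite sets gives a functor $\mathcal G(\mathcal K)\to\mathrm{Fin}$.

Now put $O_K=\lim_{b\in K}E_{\xi_b}$. This is a reduced operad, because $K$ is contractible. Put $\mathcal K_\xi(K)=\mathcal T(O_K)$. Let $\mathcal L_\xi$ be the localisation of $\mathcal G(\mathcal K_\xi)$ at the morphisms lying over bijections in $\mathrm{Fin}$.

By construction, $\xi\sim\eta$ implies $\mathcal L_\xi\simeq\mathcal L_\eta$ over $\mathrm{Fin}$. It remains to prove that $\mathcal L_\xi\simeq\mathrm{con}(S^\xi)$ over $\mathrm{Fin}$.

### Step 3. A model by round balls

For a closed tree $T$, let $X_V(T)$ be the space of families $(D_e)_{e\in T}$ of open round balls in $V$ such that $D_e\subset D_{e'}$ if $e\le e'$, and $D_e\cap D_{e'}=\emptyset$ if $e$ and $e'$ are incomparable.

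Recording the relative positions of nested balls gives a map $X_V(T)\to E_V(T)$. It is natural in $T$ and $O(V)$-equivariant. It is an equivalence, since it forgets only the position and radius of the largest ball. So $O_K(T)$ is modelled, naturally in $K$ and $T$, by the space of continuous sections over $K$ of the bundle with fibres $X_{\xi_b}(T)$.

With this model, the simplicial space of Step 1 is the nerve of the following topological category.

- An object consists of a set $A\in\mathsf F$, a ball $D(b)\subset\xi_b$, and pairwise disjoint balls $D_a(b)\subset D(b)$ for $a\in A^\circ$. All balls depend continuously on $b\in K$. If $\infty\in A$, put $D_\infty(b)=S^{\xi_b}\setminus\overline{D(b)}$.
- A morphism is a map $f:A\to A'$ in $\mathsf F$ such that $D(b)\supset D'(b)$ and $D_a(b)\subset D'_{f(a)}(b)$ for all $a\in A$ and $b\in K$.

Let $\mathcal P(K)$ be the same category with its topology forgotten. It is a preordered set, because the inclusions determine $f$.

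**Claim.** *The functor $\mathcal P(K)\to\mathcal K_\xi(K)$ is the localisation at the morphisms lying over isomorphisms of $\mathsf F$.*

We apply Lemma 5.1 with $\mathsf A=\mathsf F$ and $\mathcal D=\mathcal K_\xi(K)$. Over each $f$, the target map of the topological category is a trivial fibre bundle, as in (4). So $\mathcal D_A$ is modelled by the space $Y_A$ of objects over $A$. Likewise $(\mathcal D_{/Fc})_A$ is modelled, naturally in $c$, by the subspace $Y_A(c)$ of objects admitting a morphism to $c$.

Let $Z_A$ be the space of continuous families of injections $z_b:A\to S^{\xi_b}$, $b\in K$, such that $z_b(a)=\infty$ exactly when $a=\infty$. For an object $c=(A',D',(D'_{a'}))$, let $Z_A(c)$ consist of the families with
$$z_b(A)\subset\bigcup_{a'\in A'}D'_{a'}(b)\quad\text{for all }b\in K.$$
This set is open because $K$ is compact.

Taking the centres of the balls $D_a$ gives maps $Y_A\to Z_A$ and $Y_A(c)\to Z_A(c)$. Once these centres are fixed, the remaining data are the radii of the $D_a$ and the centre and radius of $D$. All the conditions on these data are convex. Both maps also have continuous sections, obtained by taking the $D_a$ small and $D$ large. So both are homotopy equivalences.

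To verify (∗), take balls of a small constant radius centred at the points $z_b(a)$, $a\in A^\circ$, and a ball $D$ of large constant radius. By compactness of $K$, this object maps to each of $c_1,\dots,c_r$. This proves the claim.

### Step 4. Comparison with the total space

The category $\mathcal G(\mathcal P)$ is a preordered set. An object $c$ consists of a set $\underline K$ and an object of $\mathcal P(K)$ for each $K\in\underline K$, lying over a set $A_K$. It defines an open set
$$U_c=\coprod_{K\in\underline K}\ \coprod_{a\in A_K}\{(b,v):b\in\operatorname{int}K,\ v\in D_a(b)\}\subset S^\xi.$$
Each displayed piece is homeomorphic to a Euclidean space, and $c\le c'$ implies $U_c\subset U_{c'}$. We obtain a functor $\mathcal G(\mathcal P)\to\mathrm{con}(S^\xi)$ over $\mathrm{Fin}$.

Apply Lemma 5.1 with $\mathsf A=\mathrm{Fin}$, $Z_I=\mathrm{Conf}_I(S^\xi)$ and $Z_I(c)=\mathrm{Conf}_I(U_c)$. To verify (∗), let $z$ be a configuration contained in $U_{c_1},\dots,U_{c_r}$. Let $b_1,\dots,b_s\in B$ be the distinct projections of its points.

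Choose disjoint closed discs $K_t$ around the $b_t$, and trivialise $\xi$ isometrically over them. Over $K_t$, take small constant balls around the finite points of $z$ lying over $b_t$, and a large constant ball $D$. Include $\infty$ in $A_{K_t}$ exactly when $z$ contains the point at infinity over $b_t$.

If the discs $K_t$ and the small balls are small enough, and $D$ is large enough, the resulting object $c'$ maps to every $c_i$. Each component of $U_{c'}$ contains exactly one point of $z$. This proves (∗). Hence $\mathcal G(\mathcal P)\to\mathrm{con}(S^\xi)$ is the localisation at the morphisms lying over bijections.

### Step 5. Conclusion

Localisation commutes with finite products. A map of cartesian fibrations that is a fibrewise localisation is a localisation of total categories [Hi, Proposition 2.1.4]. So by Step 3, the functor $\mathcal G(\mathcal P)\to\mathcal G(\mathcal K_\xi)$ is a localisation at a class of morphisms lying over bijections.

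By Step 4 we therefore get a factorisation over $\mathrm{Fin}$,
$$\mathcal G(\mathcal P)\to\mathcal G(\mathcal K_\xi)\to\mathrm{con}(S^\xi).$$
The first functor and the composite are localisations, so the second functor is one too. Since $\mathrm{con}(S^\xi)\to\mathrm{Fin}$ is conservative, the second functor inverts exactly the morphisms lying over bijections. Thus $\mathcal L_\xi\simeq\mathrm{con}(S^\xi)$ over $\mathrm{Fin}$. ∎

## 7. Proofs of Theorems A and B

We use Novikov's theorem that rational Pontryagin classes are topological invariants [No]. It implies that the divisibility of $p_i(M)$ in $H^{4i}(M;\mathbb Z)/\text{torsion}$ is a homeomorphism invariant.

*Proof of Theorem A.* The implication (1)⇒(2) is Proposition 5.2. The implication (2)⇒(3) follows by restricting to the stratum of singletons. The implication (3)⇒(4) is part of the James–Whitehead homotopy classification of sphere bundles with a section [JW].

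Assume (4). A reflection of the base gives $M_l\cong M_{-l}$, so we may suppose that $l=k+24t$. The map $\pi_4BSO(4)\to\pi_4BSO(n+1)=\mathbb Z$ is onto, and it sends $\rho$ to $\pm2$. Choose a lift $\xi$ of $k$. Then $\eta=\xi\pm12t\rho$ lifts $l$, for the appropriate sign.

By Theorem C(1), $\xi\sim\eta$. By Lemma 3.1, $\xi\oplus\mathbb R^{n-4}\sim\eta\oplus\mathbb R^{n-4}$. The fibrewise compactifications of these two bundles are $M_k$ and $M_l$. Theorem D gives (1).

Finally, $p_1(M_k)=\pm2k\,u$, where $u$ is the pullback of a generator of $H^4(S^4)$. The class $u$ is indivisible because the bundle has a section. So $|k|$ is a homeomorphism invariant. ∎

*Proof of Theorem B.* Take $\kappa$ and $d_0$ from Theorem C(3), and enlarge $d_0$ so that $d_0\ge m+5$. By Theorems C(3) and D, for a bundle $\xi$ of rank $d$ over $M$, the $\approx$-class of $S^\xi$ depends only on the image of $\xi$ in the finite group $\widetilde{KO}(M)/\kappa\widetilde{KO}(M)$.

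For (1) and (2) we use Mazur's stable equivalence argument [Ma]. Given a simple homotopy equivalence $f:N\to M$, choose $\xi$ of rank $d$ such that $f^*\xi$ has reduced class $TN-f^*TM$.

By general position, $f$ is homotopic to an embedding of $N$ in the interior of the disc bundle $D(\xi\oplus\mathbb R)$. Its normal bundle is stably trivial and has rank $d+1>m$, so it is trivial. The codimension is at least 3 and $f$ is simple. Hence the complement of an open tubular neighbourhood is an $s$-cobordism from $N\times S^d$ to $S^\xi$.

By the $s$-cobordism theorem, $N\times S^d\cong S^\xi$. Together with the first paragraph, this proves (1) and (2).

For (3), choose $\theta\in\widetilde{KO}(M)$ as follows. If $TM$ has a nonzero rational Pontryagin class in positive degree, let $\theta$ be its reduced class. Otherwise let $\theta$ be any element of infinite order; one exists by the hypothesis on $H^{4j}(M;\mathbb Q)$. Let $i>0$ be least such that $p_i(\theta)$ is rationally nonzero.

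For $t\ge1$, let $\xi_t$ be a bundle of rank $d$ with reduced class $t\kappa\theta$. Then $S^{\xi_t}\approx M\times S^d$. Modulo torsion, $p_i(S^{\xi_t})$ is the pullback of $(1+t\kappa)\,p_i(\theta)$ in the first case, and of $t\kappa\,p_i(\theta)$ in the second.

Pullback to $S^{\xi_t}$ preserves divisibility, because the bundle has a section. These divisibilities are distinct for distinct $t$, so the manifolds $S^{\xi_t}$ are pairwise non-homeomorphic. ∎
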